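\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sm}{\setminus}
\newcommand{\mypara}[1]{\medskip\noindent{\bf #1}}

\title{Submodular $k$-partition with multiple budgets\\ in deterministic polynomial time for fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $k$-partitioning under several submodular objectives at once. Given integer-valued submodular functions $f_1,\ldots,f_d$ on a set $V$ and budgets $b_1,\ldots,b_d$, the task is to partition $V$ into non-empty sets $V_1,\ldots,V_k$ with $\sum_i f_\ell(V_i)\le b_\ell$ for every $\ell$. We solve this problem exactly, in deterministic polynomial time, for all fixed $k$ and $d$. The functions are accessed through value oracles and need not be symmetric or monotone. Published polynomial-time algorithms reach $k=5$ for a single function. For two hypergraph cut functions, the best published exact algorithm is randomized and quasi-polynomial even when $k=2$. Our algorithm rests on two structural results. The first says that a feasible partition can either be split along a cut that we can list, or contains many sets that can change parts cheaply. The second recovers the relevant information about those sets from a constant number of terminals, however many scales the weights span.
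\end{abstract}

\section{Introduction}

Let $V$ be a set of $n$ vertices. A \emph{$k$-partition} is a partition of $V$ into $k$ non-empty parts. In \textsc{Budgeted-Submodular-$k$-Partition} we are given value oracles for submodular functions $f_1,\ldots,f_d:2^V\to\mathbb{Z}$, a bound $W\ge 2$ on their absolute values, and integers $b_1,\ldots,b_d$. A $k$-partition $(V_1,\ldots,V_k)$ is \emph{feasible} if
\[
\sum_{i=1}^k f_\ell(V_i)\le b_\ell\qquad\text{for all }\ell\in[d].
\]
The goal is to find a feasible $k$-partition or to report that none exists. Both $k\ge2$ and $d\ge1$ are constants throughout, and ``polynomial'' means polynomial in $n$ and $\log W$.

\mypara{Hypergraphs.} Take a hypergraph with non-negative costs $c$, and choose a vertex $r(e)$ in each hyperedge $e$. The function $f(X)=\sum\{c(e): r(e)\in X,\ e\not\subseteq X\}$ is submodular, and $\sum_i f(V_i)$ is the cost of the hyperedges that cross the partition \cite{OFN12}. Thus our problem contains \textsc{Hypergraph-$k$-Cut} with $d$ cost functions. With one cost function, that problem is polynomial-time solvable for fixed $k$ \cite{CXY19,CC20}. Beideman, Chandrasekaran, and Wang \cite{BCW21} showed further that every minimum $k$-cut-set can be recovered from minimum $(S,T)$-terminal cuts with $|S|,|T|=O(k)$.

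Two natural extensions lie beyond those methods. One replaces the hypergraph by an arbitrary submodular function. This is \textsc{Submodular-$k$-Partition} \cite{ZNI05}, for which published algorithms reach $k=5$ \cite{LSX26}. The other allows several objectives. Here Chandrasekaran, Chekuri, and Zhu \cite{CCZ26} recently gave a randomized quasi-polynomial algorithm for hypergraphs with $k=2$, and left polynomial time open even for $d=2$. We handle both extensions simultaneously.

\begin{theorem}\label{thm:main}
For all fixed $k$ and $d$, there is a deterministic polynomial-time algorithm for \textsc{Budgeted-Submodular-$k$-Partition}.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix $k$ and $d$. For $d$ submodular functions, and in particular for $k$-cuts of a hypergraph of any rank with $d$ cost functions, the following can be computed deterministically.
\begin{enumerate}[(i)]
\item In polynomial time, a $k$-partition minimizing the largest of the $d$ objectives, or minimizing one objective subject to budgets on the others.
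\item In time polynomial in $n$, $\log W$, and the size of the output, all Pareto-optimal cost vectors together with a $k$-partition attaining each.
\end{enumerate}
\end{corollary}

Already in graphs, the problem is NP-hard if $k$ is part of the input \cite{GH94} or if $d$ is part of the input \cite{AZ06}. It is also NP-hard for $k=d=2$ if two given vertices must be separated \cite{PY00}. Our running time is weakly polynomial, and its exponent is a large function of $k$ and $d$.

\subsection{Technical overview and main structural results}\label{sec:overview}

The algorithm maintains a partition $\cR$ of $V$ into $q<k$ \emph{regions}, starting from $\cR=\{V\}$. Fix a feasible $k$-partition $\cP=(V_1,\ldots,V_k)$ that refines $\cR$. A \emph{splitter} is a union of parts of $\cP$ that is a non-empty proper subset of a region. It suffices to compute a polynomial-size list containing a splitter, since $k-1$ successive splitters determine $\cP$.

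We first normalize. Replace $f_\ell(X)$ by $f_\ell(X)-f_\ell(\emptyset)+2W|X|$, and then by $\sum_{R\in\cR}f_\ell(X\cap R)$. This shifts the objective by the same amount on all $k$-partitions refining $\cR$. Now each $f_\ell$ is monotone, vanishes on $\emptyset$, is additive over the regions, and is bounded by an integer $B=O(nW)$. We write $c_\ell(\cP)=\sum_i f_\ell(V_i)-f_\ell(V)$ and shift the budgets so that feasibility reads $c_\ell(\cP)\le b_\ell$. We use the information-theoretic notation
\[
f(X\mid C)=f(X\cup C)-f(C),\qquad I(X;Y\mid C)=f(X\mid C)-f(X\mid Y\cup C),
\]
with a subscript to indicate the function when needed. A set is \emph{pure} if it lies inside one part of $\cP$. The index of that part is its \emph{label}.

\mypara{Pins.} In a hypergraph, much of the cost of $\cP$ may come from large hyperedges that nearly every partition cuts. These hide the light hyperedges that decide feasibility. We remove their effect by passing to a minor. For disjoint $C,D\subseteq V$, let $f^{C,D}$ be the function $f(\cdot\mid C)$ on $V\sm(C\cup D)$. The \emph{$\ell$-residual} of $(C,D)$ is the cost of $\cP$ in this minor:
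\[
c^{C,D}_\ell(\cP)=\sum_{j}f_\ell(V_j\sm D\mid C)-f_\ell(V\sm D\mid C).
\]
We call $(C,D)$ a \emph{pin} if each of $C$ and $D$ is presented as a union of at most $k$ pure sets.

\mypara{Flowers.} A \emph{forest} is a map $\pi:\cN\to[k]$, with $\cN\subseteq[k]$, whose arcs $(i,\pi(i))$ form one in-tree on the indices of the parts in each region. So $|\cN|=k-q$. A \emph{tuple} is a family $X=(X_i)_{i\in\cN}$ of non-empty sets $X_i\subseteq V_i$. We also write $X$ for its union. The sets $X_i$ and the sets $R\sm X$ for $R\in\cR$ form a $k$-partition, whose cost is
\begin{equation}\label{eq:tuplecost}
c_\ell(X)=\sum_{i\in\cN}f_\ell(X_i)+f_\ell(V\sm X)-f_\ell(V).
\end{equation}
A \emph{flower} of size $M$ and \emph{widths} $\theta_1,\ldots,\theta_d$ consists of a forest $\pi$, pairwise disjoint tuples $Y^1,\ldots,Y^M$, and sets $T_{\ell,j}\subseteq V_j$ disjoint from these tuples, such that
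\[
I_\ell\bigl(Y^a_i;\,V_i\sm Y^a_i\bigm| T_{\ell,\pi(i)}\bigr)\le\theta_\ell\qquad\text{for all }a,\ i,\ \ell .
\]
The sets $Y^a_i$ are its \emph{petals}. The inequality implies that moving a petal from $V_i$ to $V_{\pi(i)}$ raises the $\ell$-th cost by at most $\theta_\ell$.

Our first structural theorem turns pins into a splitter or a flower.

\begin{theorem}\label{thm:dichotomy}
Let $M\ge k$ be a constant. There is a deterministic polynomial-time algorithm that receives pairs $(C_\ell,D_\ell)$ and integers $s_\ell\ge1$ for $\ell\in[d]$, and outputs a list of subsets of $V$ with the following property. If each $(C_\ell,D_\ell)$ is a pin with $\ell$-residual at most $s_\ell$, then either the list contains a splitter, or $\cP$ has a flower of size $M$ with widths $\theta_\ell\ge s_\ell/(16M)$ such that
\begin{equation}\label{eq:flowercost}
c_\ell(Y^a)\le c_\ell(\cP)-2M\theta_\ell+s_\ell/4\qquad\text{for all }a,\ \ell .
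\end{equation}
\end{theorem}

The tuples of such a flower are almost feasible. If they are not feasible, they supply a pin of smaller residual for some objective. One could guess this pin and repeat. However, the number of repetitions is not bounded by a constant, and each one multiplies the running time by a polynomial. Our second structural theorem avoids this. It builds the better pin from scratch, using only one vertex from each petal.

\begin{theorem}\label{thm:recovery}
There are a constant $M=M(k,d)\ge k$ and a deterministic polynomial-time algorithm that outputs either a feasible $k$-partition or a list $\Sigma$ of pairs with the following property. For every feasible $\cP$ refining $\cR$ and every flower of $\cP$ of size $M$ with widths in $[1/(16M),B]$, there exist $\ell\in[d]$ and $a\in[M]$ such that $\Sigma$ contains a pin of $\ell$-residual at most $M\theta_\ell$, and
\begin{equation}\label{eq:heavyflower}
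c_\ell(Y^a)\ge b_\ell+1-M\theta_\ell .
\end{equation}
\end{theorem}

Applied to the best pins in $\Sigma$, Theorem \ref{thm:dichotomy} must therefore produce a splitter.

\mypara{Organization.} Section \ref{sec:related} reviews earlier work, and Section \ref{sec:prelim} collects basic inequalities. Section \ref{sec:algo} derives Theorem \ref{thm:main} from the two structural theorems, which are proved in Sections \ref{sec:dichotomy} and \ref{sec:recovery}. Section \ref{sec:conclusion} lists open problems.

\subsection{Related work}\label{sec:related}

\mypara{One objective.} Goldschmidt and Hochbaum \cite{GH94} solved \textsc{Graph-$k$-Cut} for fixed $k$ by recovering one part from a bounded number of terminals. This idea was carried to hypergraphs in \cite{CC20,BCW21}, and we follow its outline of listing candidates for a cut and recursing. For general submodular functions, polynomial-time algorithms were given for $k=2$ by Queyranne \cite{Que98}, for $k=3$ by Okumoto, Fukunaga, and Nagamochi \cite{OFN12}, for $k=4$ by Hirayama, Liu, Makino, Shi, and Xu \cite{HLMSX}, and for $k=5$ by Liu, Shi, and Xu \cite{LSX26}. Unlike ours, these algorithms apply to real-valued functions.

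\mypara{Several objectives.} Armon and Zwick \cite{AZ06} solved the case $k=2$ in graphs by observing that an optimal cut is near-minimum for a weighted sum of the objectives. Hypergraphs of bounded rank were treated in \cite{AMMQ15,BCX20}. In unbounded rank there can be exponentially many near-minimum cuts. For that case and $k=2$, the algorithms of \cite{CCZ26} are a randomized approximation scheme and a randomized exact algorithm with running time $m^{O(d\log n)}$, where $m$ is the number of hyperedges. Working on an objective whose budget is violated by many simple solutions is an idea from this literature \cite{AMR17,BCX20,CCZ26}.

\mypara{Other ideas used.} Removing global correlation by conditioning on a few variables is known as pinning or correlation rounding \cite{Mon08,RT12}. The cores defined below are special extreme sets \cite{Nag10}. We use the disjointness of minimal isolating cuts \cite{LP20,CQ21} and Edmonds' greedy vectors \cite{Edm70}. The words flower and petal are borrowed from matroid connectivity \cite{OSW04}, with a different definition.

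\subsection{Preliminaries}\label{sec:prelim}

We use one algorithmic result: a submodular function given by a value oracle can be minimized in strongly polynomial time \cite{IFF01,Sch00}. This also yields the unique minimal minimizer among the sets that contain one given set and avoid another. To \emph{guess} an object is to branch over polynomially many possibilities. Each procedure makes a constant number of guesses, and we analyze the branch in which they are all correct. A branch is abandoned if it exceeds this number or reaches an undefined step.

Let $f$ be submodular with $f(\emptyset)=0$. On disjoint sets, $I(X;Y\mid C)$ is non-negative, is symmetric in $X$ and $Y$, and obeys the chain rule $I(X;Y\cup Y'\mid C)=I(X;Y\mid C)+I(X;Y'\mid Y\cup C)$. If $f$ is monotone, the same holds for arbitrary sets. Consequently, $I$ does not increase when elements of $X$ or $Y$ are discarded or moved into the condition, and
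\begin{equation}\label{eq:triangle}
I(X;Y\mid C)\le I(X;E\mid C)+I(X;Y\mid C\cup E).
\end{equation}
Let $A$ be the disjoint union of $A_1,\ldots,A_m$, let $C\cap A=\emptyset$, and write $A_{<r}=A_1\cup\dots\cup A_{r-1}$. Expanding $f(X\cap A\mid C)$, $f(A\sm X\mid C)$, and $f(A\mid C)$ along $A_1,\ldots,A_m$ gives
\begin{equation}\label{eq:super}
\sum_r I(X\cap A_r;\,A_r\sm X\mid C\cup A_{<r})\le I(X\cap A;\,A\sm X\mid C).
\end{equation}

A \emph{connectivity function} is a symmetric submodular function $\lambda$ with $\lambda(\emptyset)=0$. It is non-negative and posimodular: $\lambda(X\sm Y)+\lambda(Y\sm X)\le\lambda(X)+\lambda(Y)$. In particular, each of $\lambda(X\cup Y)$, $\lambda(X\cap Y)$, and $\lambda(X\sm Y)$ is at most $\lambda(X)+\lambda(Y)$. Also $I_\lambda(X;V\sm X)=2\lambda(X)$.

The function $\lambda_f(X)=I_f(X;V\sm X)$ is a connectivity function. We write $\lambda^{C,D}$ for the connectivity function of $f^{C,D}$, extended to all subsets of $V$ by ignoring $C\cup D$. Enlarging $C$ or $D$ increases neither $\lambda^{C,D}$ nor the residual. For every union $U$ of parts, $\lambda^{C,D}(U)$ is at most the residual. For $X$ disjoint from $C\cup D$, the chain rule applied to $C$, $V\sm(C\cup D\cup X)$, and $D$ gives
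\begin{equation}\label{eq:minor}
\lambda_f(X)\le\lambda^{C,D}(X)+\lambda_f(C)+\lambda_f(D).
\end{equation}

For $\rho>0$, a \emph{$\rho$-core} of a connectivity function $\lambda$ is a minimal non-empty set $X$ with $\lambda(X)\le\rho$. A set $S$ \emph{splits} $X$ if both $X\cap S$ and $X\sm S$ are non-empty.

\begin{lemma}\label{lem:cores}
The $\rho$-cores are pairwise disjoint and can be listed in polynomial time. No set $S$ with $\lambda(S)\le\rho/2$ splits a $\rho$-core.
\end{lemma}
\begin{proof}
Two distinct intersecting cores would violate posimodularity. A core inside a given set, if there is one, can be found by repeated minimization over non-empty subsets. Removing it and repeating finds all cores. Finally, if $S$ splits a core $X$, then
\[
2\rho<\lambda(X\cap S)+\lambda(X\sm S)\le 2\lambda(X)+2\lambda(S)-\lambda(X\cup S)-\lambda(S\sm X)\le\lambda(X)+2\lambda(S).\qedhere
\]
\end{proof}

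Now fix one objective and drop its index. Let $\Phi(S)=\sum_j f(S\cap V_j)-f(S)$ be the cost of $\cP$ restricted to $S$. For $X\subseteq V_j\sm S$ we have
\begin{equation}\label{eq:increment}
\Phi(S\cup X)-\Phi(S)=I(X;\,S\sm V_j\mid S\cap V_j),
\end{equation}
so $\Phi$ is monotone. For any forest $\pi$, adding the parts one at a time with parents before children shows that
\begin{equation}\label{eq:forest}
\Phi(S)\ge\sum_{i\in\cN}I(S\cap V_i;\,S\cap V_{\pi(i)}).
\end{equation}
Expanding the definitions shows that every tuple $X$ satisfies
\begin{equation}\label{eq:exchange}
c(X)-c(\cP)=\sum_{i\in\cN}I(X_i;\,V_i\sm X_i)-\Phi(V\sm X).
\end{equation}

\section{Partitioning Algorithm}\label{sec:algo}

Let $M$ be the constant of Theorem \ref{thm:recovery}. We run the following procedure on $\cR=\{V\}$, and report infeasibility if it never outputs a partition.

\begin{quote}
\underline{Algorithm Split$(\cR)$}
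\begin{enumerate}
\item If $|\cR|=k$, output $\cR$ if it is feasible, and return.
\item Normalize the functions for $\cR$ and run the algorithm of Theorem \ref{thm:recovery}. If it finds a feasible partition, output it and return. Otherwise let $\Sigma$ be its list, with $(\emptyset,\emptyset)$ added.
\item For every choice of $d$ members of $\Sigma$ and powers of two $s_1,\ldots,s_d\in[1,2kB]$, run the algorithm of Theorem \ref{thm:dichotomy}.
\item For every listed set $U$ that is a non-empty proper subset of a region $R$, call Split on $\cR$ with $R$ replaced by $U$ and $R\sm U$.
\end{enumerate}
\end{quote}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The recursion has depth less than $k$ and polynomial branching, and it outputs only feasible partitions. It remains to show the following. If a feasible $\cP$ refines $\cR$ and Step 3 is reached, then Step 3 lists a splitter.

For each $\ell$, let $s_\ell\ge1$ be the least power of two such that $\Sigma$ contains a pin with $\ell$-residual at most $s_\ell$. The pin $(\emptyset,\emptyset)$ shows that $s_\ell\le 2kB$. Suppose that these pins and these numbers yield no splitter. Then Theorem \ref{thm:dichotomy} gives a flower satisfying \eqref{eq:flowercost}. Replace each $\theta_\ell$ by $\min\{\theta_\ell,B\}$. These are still valid widths, and \eqref{eq:flowercost} still holds.

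Apply Theorem \ref{thm:recovery} to this flower. For the resulting $\ell$, inequalities \eqref{eq:flowercost} and \eqref{eq:heavyflower} together with $c_\ell(\cP)\le b_\ell$ give $1+M\theta_\ell\le s_\ell/4$. Hence $s_\ell/4$ is a power of two that is at least $1$, and $\Sigma$ contains a pin of $\ell$-residual at most $s_\ell/4$. This contradicts the choice of $s_\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (i) follows by binary search. For (ii), let $F$ be the set of Pareto-optimal vectors found so far. Any other Pareto-optimal vector is smaller than each $z\in F$ in some coordinate. It is therefore bounded by a vector $b$ that bounds no member of $F$ and has $b_\ell\in\{z_\ell-1:z\in F\}\cup\{kW\}$ for all $\ell$. There are at most $(|F|+1)^d$ such vectors, and we test them all. If one admits a feasible partition, lexicographic minimization under those budgets yields a new Pareto-optimal vector.
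\end{proof}

\section{Proof of Theorem \ref{thm:dichotomy}}\label{sec:dichotomy}

We first reduce the task to labeling certain pure sets, called blocks. We then give tests that restrict the possible labels of each block. Finally, we show that the tests either determine a splitter or leave enough freedom for a flower.

\subsection{Reduction to blocks}

\begin{lemma}\label{lem:blocks}
Let $\lambda$ be a connectivity function on $\Omega\subseteq V$ with $\lambda(U\cap\Omega)\le1$ for every union $U$ of parts of $\cP$. Let $\rho\in(0,1]$ be a constant. With a constant number of guesses we can compute a family $\cX$ of disjoint non-empty pure subsets of $\Omega$, called blocks, such that:
\begin{enumerate}[(i)]
\item $\lambda(\bigcup\cJ)\le K+\rho|\cJ|$ for all $\cJ\subseteq\cX$, where $K$ depends only on $k$ and $\rho$;
\item for every union $U$ of parts, $U\cap\Omega$ can be computed in polynomial time from the set of blocks contained in $U$.
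\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=\rho/8$, $N=\lceil24/\alpha\rceil$, $\delta=\alpha/(16N^2)$, and $\eta=2N^2\delta=\alpha/8$. We maintain a connectivity function $g$ on a subset of $\Omega$, and a set $Z$ of \emph{terminals} in its ground set. Initially $g=\lambda$ and $Z=\Omega$. Complements are taken in the current ground set. For $S\subseteq Z$ let
\[
\kappa(S)=\min\{g(X):X\cap Z=S\}.
\]
Our potential is the sum of $\kappa(U\cap Z)$ over the $2^k$ unions $U$. It is initially at most $2^k$.

We use two operations. \emph{Dropping} a terminal removes it from $Z$ but not from the ground set. \emph{Reducing} by a set $A$ removes $A$ from the ground set and from $Z$, and replaces $g$ by the connectivity function
\[
g'(X)=\tfrac12\bigl(g(X)+g(X\cup A)-g(A)\bigr).
\]
If $X\cap A=\emptyset$, then $g(X)\le g'(X)+g(A)$. For arbitrary $X$, the inequality $g(X\cup A)\le g(X)+g(A)-g(X\cap A)$ gives
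\begin{equation}\label{eq:reduce}
g'(X\sm A)\le g(X)-\tfrac12 I_g(X\cap A;\,\overline X).
\end{equation}
So neither operation increases $\kappa(S\cap Z)$ for any fixed set $S$.

We process the vertices $z\in\Omega$ in a fixed order.
\begin{itemize}
\item If $\kappa(\{z\})\le\alpha$, then $z$ is \emph{frozen} and remains a terminal for good.
\item Otherwise, suppose some union $U\ni z$ has $\kappa((U\cap Z)\sm\{z\})\le\kappa(U\cap Z)$. Then $z$ becomes \emph{pending} for one such $U$ and remains a terminal for now.
\item Otherwise $z$ is \emph{eliminated}, and we drop it.
\end{itemize}
When the set $J$ of vertices pending for some $U$ reaches size $N$, the current \emph{epoch} ends. We compute a set $A$ of minimum $g$-value with $A\cap Z=J$, reduce by $A$, and drop all other pending vertices. We also drop any pending vertices left at the very end.

\begin{claim}
Each completed epoch has $g(A)\le2N$ and lowers the potential by at least $\delta$.
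\end{claim}
\begin{proof}
Let $\kappa_0\le1$ be the value of $\kappa(U\cap Z)$ at the start of the epoch. For $z\in J$, take minimizers $S_z^+\ni z$ and $S_z^-\not\ni z$ for the two values compared when $z$ was processed. Both have $g$-value at most $\kappa_0$. Both agree with $U$ on all other terminals of that moment, and these include $J\sm\{z\}$. The union of the sets $S_z^+\sm S_z^-$ is a candidate for $A$, so $g(A)\le2N$.

Let $Z$ be the terminal set just before the reduction. Let $\mathcal L$ be the lattice of sets that agree with $U$ on $Z\sm J$, and let $\kappa_1\le\kappa_0$ be the minimum of $g$ on $\mathcal L$. If $\kappa_1<\kappa_0-\delta$, we are done by \eqref{eq:reduce}. Otherwise each $S_z^\pm$ lies in $\mathcal L$ and has value at most $\kappa_1+\delta$. The function $g-\kappa_1$ is non-negative and submodular on $\mathcal L$, hence subadditive under unions and intersections. Define
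\[
S=\bigcap_{z\in J}S_z^+\ \cap\bigcap_{\{z,z'\}\in\binom J2}(S_z^-\cup S_{z'}^-),\qquad Y_z=S\sm S_z^- .
\]
The sets $Y_z$ are pairwise disjoint, and $z\in Y_z\subseteq S_z^+\sm S_z^-$. For $J'\subseteq J$, the set $S\sm\bigcup_{z\in J'}Y_z$ is an expression with at most $2N^2$ occurrences of the sets $S_z^\pm$. Its value therefore lies in $[\kappa_1,\kappa_1+\eta]$.

It follows that $g(\bigcup_z Y_z)\le3$, and so $g(A)\le3$. Put $X_z=A\cap Y_z$. Then $g(\bigcup_z X_z)\le6$. Moreover $g(X_z)>\alpha$, because $z$ was not frozen and $X_z$ contains $z$ but no other terminal of that moment. Since
\[
g\Bigl(\bigcup_z X_z\Bigr)=\sum_z\bigl(g(X_z)-I_g(X_z;X_{<z})\bigr),
\]
some $z$ has $I_g(X_z;X_{<z})\ge\alpha-6/N\ge3\alpha/4$. On the other hand, \eqref{eq:triangle} gives
\[
I_g(X_z;X_{<z})\le I_g(A\cap S;\overline S)+I_g(Y_z;Y_{<z}\mid\overline S).
\]
By symmetry of $g$, the last term equals $g(S\sm Y_z)+g(S\sm Y_{<z})-g(S)-g(S\sm Y_{\le z})\le2\eta$. Hence $I_g(A\cap S;\overline S)\ge\alpha/2$. By \eqref{eq:reduce}, the new value of $\kappa(U\cap Z)$ is at most $\kappa_1+\eta-\alpha/4\le\kappa_0-\delta$.
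\end{proof}

Thus at most $2^k/\delta$ epochs are completed, and only a constant number of vertices are ever pending. We guess these vertices, their labels, and the unions for which they are pending. The process can then be carried out without knowing $\cP$.

Given $U$ on the frozen vertices, we recover $U$ on the eliminated vertices in reverse order. Indeed, when $z$ was eliminated, its correct side of $U$ gave a strictly smaller value of $\kappa$ than the wrong side. (If $z\notin U$, apply the rule to the complementary union.)

Let $g$ now be the final function. It satisfies $g(U)\le1$ for all unions $U$, restricted to its ground set. On subsets of that ground set it also satisfies $\lambda\le g+K$, where $K=2^{k+1}N/\delta$. For each frozen $z$, let $C_z$ be the minimal minimizer defining $\kappa(\{z\})$. Then $g(C_z)\le\alpha$, and the sets $C_z$ are pairwise disjoint by posimodularity.

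Call $z$ \emph{exceptional} if $g(U\cap C_z)>\rho/2$ for some union $U$. In that case
\[
I_g(U\cap C_z;\,C_z\sm U\mid C_{<z})\ge I_g(U\cap C_z;\,C_z\sm U)-I_g(C_z;C_{<z})\ge 2g(U\cap C_z)-4\alpha>\rho/2 .
\]
By \eqref{eq:super}, the left-hand sides for a fixed $U$ sum to at most $2g(U)\le2$. So the number of exceptional vertices is constant, and we guess them and their labels.

Let $\cX$ consist of the $\rho$-cores of $g$ that lie in a set $C_z$ with $z$ not exceptional. They are disjoint and pure by Lemma \ref{lem:cores}, and (i) holds. For (ii), we claim that a non-exceptional frozen $z$ lies in $U$ if and only if there is a set $S$ with $z\in S\subseteq C_z$ and $g(S)\le\rho/2$ that avoids all blocks outside $U$. This condition can be tested by submodular minimization. If $z\in U$, take $S=U\cap C_z$. If $z\notin U$ and $S$ exists, then $S\cap(C_z\sm U)$ is non-empty and has value at most $\rho$. It therefore contains a block outside $U$, a contradiction.
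\end{proof}

We apply the lemma to the given pins. Guess the labels of the pure sets that form them, and let $\Omega$ be the set of vertices lying in none of the pins. Enlarge each $C_\ell$ to $V\sm(\Omega\cup D_\ell)$. Then
\[
\lambda=\sum_\ell\lambda_\ell^{C_\ell,D_\ell}/(ds_\ell)
\]
satisfies the hypothesis of Lemma \ref{lem:blocks} on $\Omega$. We take $\rho=1/(64dM)$.

Let $\cJ_1\subseteq\cX$ maximize $\lambda(\bigcup\cJ)-2\rho|\cJ|$, and let $\cJ_2$ maximize the same quantity among subfamilies of $\cX\sm\cJ_1$. By (i), both have at most $K/\rho$ members. We guess them and their labels. Put $C'=\bigcup\cJ_1$ and $D'=\bigcup\cJ_2$. Adding any other block $X$ to $C'$, or to $D'$, raises $\lambda$ by at most $2\rho$. For every submodular $F$ on $\Omega$, expanding the definitions gives
\[
\lambda_F(C'\cup X)-\lambda_F(C')+\lambda_F(D'\cup X)-\lambda_F(D')=\lambda_F^{C',D'}(X)+\lambda_F^{D',C'}(X).
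\]
Now add $C'$ to each $C_\ell$, add $D'$ to each $D_\ell$, and remove $\cJ_1\cup\cJ_2$ from $\cX$. The identity shows that every $X\in\cX$ satisfies
\begin{equation}\label{eq:light}
I_\ell\bigl(X;\,V\sm(D_\ell\cup X)\bigm| C_\ell\bigr)\le 4\rho ds_\ell=\frac{s_\ell}{16M}=:\tau_\ell\qquad\text{for all }\ell .
\end{equation}
The labels of all vertices of $C_\ell\cup D_\ell$ are known.

\subsection{Tests on blocks}

Let $N=8M$ from now on. We make the following two selections for each objective $\ell$, dropping $\ell$ from the notation. They involve a constant number of blocks, which we guess together with their labels.

\mypara{First selection.} Let $S_0$ maximize $\Phi$ among unions of $C$ with at most $2k$ blocks. For $t=0,\ldots,N-1$, obtain $S_{t+1}$ from $S_t$ by adding the block that increases $\Phi$ the most, if any block remains. Let $\gamma$ be the smallest of the $N$ increases, and let $T$ be the set $S_t$ just before that step. Put $T_j=T\cap V_j$. For $i\ne j$, let $h_{ij}$ maximize $I(h;T_i)$ among blocks $h\subseteq V_j\sm T$, if there is one. Let $S^+$ be the union of $S_N$ and all the $h_{ij}$. Then
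\begin{equation}\label{eq:gain1}
\Phi(S^+)-\Phi(S_0)\ge N\gamma .
\end{equation}

\mypara{Second selection.} For each $i\in[k]$, put $D^i=D\cap V_i$ and define
\[
G_i(O)=f\bigl(D^i\bigm| V\sm(D^i\cup O)\bigr)\qquad\text{for }O\subseteq V\sm D^i .
\]
This function is monotone. In this selection we use only blocks disjoint from $V_i\cup S^+$. Let $O_{i,0}$ maximize $G_i$ among unions of $D\sm V_i$ with at most $k$ such blocks. Extend it greedily for $N$ steps, as above, to $O_{i,N}$. Let $\gamma_i$ be the smallest increase, and let $O_i$ be the set just before that step. Then
\begin{equation}\label{eq:gain2}
G_i(O_{i,N})-G_i(O_{i,0})\ge N\gamma_i .
\end{equation}

A \emph{candidate} is a block not selected for any objective. Guess which parts lie in which region. The \emph{list} $L(X)$ of a candidate $X$ consists of the indices $j$ such that $V_j$ lies in the region of $X$ and the following hold for every objective:
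\begin{enumerate}[(T1)]
\item $I(X;\,T\sm T_j\mid T_j)\le\gamma$;
\item for all $i\ne j$, the block $h_{ij}$ exists and $I(X;T_i)\le I(h_{ij};T_i)$;
\item for all $i\ne j$, we have $G_i(O_i\cup X)-G_i(O_i)\le\gamma_i$.
\end{enumerate}
The lists are computable. By \eqref{eq:increment} and the maximality of the selections, $L(X)$ contains the label of $X$.

Given a forest $\pi$, call a tuple $X$ \emph{admissible} if each $X_i$ is a candidate with $\pi(i)\in L(X_i)$. Call it \emph{safe} if, for every objective and every $i\in[k]$,
\begin{equation}\label{eq:safe}
G_i\bigl((D\sm V_i)\cup X\bigr)\le G_i(O_{i,0}).
\end{equation}
For each objective put $\theta=\tau+\gamma+\max_i\gamma_i$.

\begin{lemma}\label{lem:safe}
Let $X$ be admissible and safe. Then, for every objective, $I(X_i;V_i\sm X_i\mid T_{\pi(i)})\le\theta$ for all $i\in\cN$, and $c(X)\le c(\cP)-2M\theta+s/4$.
\end{lemma}

\begin{proof}
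Write $\gamma'=\gamma+\tau$. Recall that $C\subseteq T$. By \eqref{eq:triangle}, (T1), and \eqref{eq:light}, for $j\in L(X_i)$ and $A\subseteq V\sm(D\cup X_i)$ we have
\begin{equation}\label{eq:explained}
I(X_i;A\mid T_j)\le I(X_i;C\mid T_j)+I(X_i;A\mid C\cup T_j)\le\gamma' .
\end{equation}

Fix $i\in\cN$ and let $j=\pi(i)$. Put $A=V\sm(O_i\cup D^i\cup X_i)$. This set avoids $D$ and contains $T_j$, and $V_i\sm X_i\subseteq A\cup D^i$. Hence
\[
I(X_i;V_i\sm X_i\mid T_j)\le I(X_i;A\mid T_j)+I(X_i;D^i\mid A).
\]
The last term equals $G_i(O_i\cup X_i)-G_i(O_i)$. So the sum is at most $\gamma'+\gamma_i\le\theta$, by \eqref{eq:explained} and (T3). This proves the first assertion.

Put $a_i=I(X_i;T_j)$, $h=h_{ij}$, and $m_i=I(T_i;T_j\cup h)$. Since $i\in L(X_i)$, inequality \eqref{eq:explained} gives $I(X_i;T_j\cup h\mid T_i)\le\gamma'$. With (T2) and \eqref{eq:triangle}, this yields $I(h;T_i)\ge I(X_i;T_i)\ge a_i-\gamma'$. Therefore
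\[
I(X_i;T_j\mid h)\le I(T_i;T_j\mid h)+I(X_i;T_j\mid T_i\cup h)\le m_i-a_i+2\gamma',
\]
and so $I(X_i;h)\ge 2a_i-m_i-2\gamma'$.

We sum this over $i\in\cN$. By \eqref{eq:forest}, $\sum_i m_i\le\Phi(S^+)$. By \eqref{eq:forest} and the choice of $S_0$, also $\sum_i I(X_i;h_{i,\pi(i)})\le\Phi(S_0)$, since at most $2k$ blocks are involved. Using \eqref{eq:gain1}, we obtain
\begin{equation}\label{eq:suma}
\sum_{i\in\cN}a_i\le\tfrac12\bigl(\Phi(S_0)+\Phi(S^+)\bigr)+k\gamma'\le\Phi(S^+)-N\gamma/2+k\theta .
\end{equation}

Next let $i\in[k]$ maximize $\gamma_i$. Put $O=O_{i,N}$ and $S=V\sm X$. Since $O\subseteq S\sm V_i$ and $D^i\subseteq S\cap V_i$, submodularity gives
\begin{align*}
\Phi(S)-\Phi(S\sm O)&=\sum_{j\ne i}f\bigl(O\cap V_j\bigm|(S\cap V_j)\sm O\bigr)-f(O\mid S\sm O)\\
&\ge f\bigl(O\bigm| S\sm(O\cup D^i)\bigr)-f(O\mid S\sm O)\ =\ G_i(X\cup O)-G_i(X).
\end{align*}
By monotonicity of $G_i$, \eqref{eq:safe}, and \eqref{eq:gain2}, this is at least $N\gamma_i$. As $S^+\subseteq S\sm O$, we conclude that $\Phi(V\sm X)\ge\Phi(S^+)+N\max_i\gamma_i$.

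Finally, $I(X_i;V_i\sm X_i)\le a_i+\theta$ by \eqref{eq:triangle} and the first assertion. Substituting these bounds and \eqref{eq:suma} into \eqref{eq:exchange} gives
\[
c(X)-c(\cP)\le 2k\theta-\tfrac N2(\theta-\tau)\le-2M\theta+s/4 .\qedhere
\]
\end{proof}

\subsection{A splitter or a flower}

Suppose that at most $k$ candidates, with union $X$, violate \eqref{eq:safe} for some objective and some $i$. By the choice of $O_{i,0}$, one of them lies in $V_i$. So if all but one are known to have labels other than $i$, the remaining one has label $i$. For a family $\cK$ of candidates with known labels, let $\cl(\cK)$ be the family obtained by applying this rule exhaustively. The operator $\cl$ is monotone and idempotent. The family $\cl(\cK)$ and its labels can be computed in polynomial time.

Given $\cK$, draw an arc $i\to j$, for $i\ne j$, if some candidate $X\subseteq V_i$ outside $\cl(\cK)$ has $j\in L(X)$. Arcs can only disappear as $\cK$ grows. Starting from $\cK=\emptyset$, repeat the following.

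\mypara{Case 1.} The digraph on the parts of some region is not strongly connected. Then a non-empty proper subset $J$ of its indices has no entering arc. Put $U=\bigcup_{j\in J}V_j$. A candidate $X\notin\cl(\cK)$ lies in $U$ if and only if $L(X)\cap J\ne\emptyset$. All other blocks and all vertices outside $\Omega$ have known labels. By Lemma \ref{lem:blocks}(ii), the splitter $U$ can be computed from $J$ and the labeled family $\cK$. We stop.

\medskip
If Case 1 does not apply, choose a forest $\pi$ among the arcs. There is then an admissible tuple of candidates outside $\cl(\cK)$.

\mypara{Case 2.} Some such tuple is safe. Record it together with $\pi$, and add its blocks to $\cK$.

\mypara{Case 3.} No such tuple is safe. Choose one, $X$, for which $\cl(\cK\cup X)$ is inclusion-wise maximal, regarding $X$ as a family of blocks. It violates \eqref{eq:safe} for some $i$. Its blocks have distinct labels, so $i\in\cN$ and $X_i\in\cl(\cK\cup(X\sm\{X_i\}))$.

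Replace $X_i$ by any candidate $X'\subseteq V_i$ outside $\cl(\cK)$ with $\pi(i)\in L(X')$. The new tuple is admissible, and its closure together with $\cK$ contains $\cl(\cK\cup X)$. By maximality the two closures are equal, so $X'\in\cl(\cK\cup X)$. We add the blocks of $X$ to $\cK$, and the arc $i\to\pi(i)$ disappears.

\medskip
Case 3 occurs at most $k^2$ times, and there are at most $k^k$ forests. So within $k^2+Mk^k$ steps, either Case 1 occurs or $M$ tuples are recorded with the same forest.

In the first event $|\cK|$ is bounded by a constant. The algorithm lists the splitter by guessing $\cK$, its labels, and $J$. In the second event the recorded tuples are pairwise disjoint and avoid the sets $T_j$ of every objective. By Lemma \ref{lem:safe}, they form the required flower, with widths $\theta_\ell\ge\tau_\ell=s_\ell/(16M)$. This proves Theorem \ref{thm:dichotomy}. \qed

\section{Proof of Theorem \ref{thm:recovery}}\label{sec:recovery}

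The algorithm keeps one scale $s_\ell$ for each objective, together with a connectivity function in which unions of petals have value at most $s_\ell$. It uses these functions to find subsets of the petals. The subsets either give a feasible partition or allow one scale to be halved. The same terminals serve at every scale.

Most of the subsets found are correct, but we cannot tell which. We therefore work with probability distributions over them. These have polynomial support and are computed explicitly, so the algorithm is deterministic.

\subsection{Finding subsets of petals}

\begin{lemma}\label{lem:pieces}
Let $\lambda$ be a connectivity function on $V$, and let $t_{r,v}$, for $r\in[m]$ and $v\in[p]$, be distinct vertices. In polynomial time we can compute a partition $A_1,\ldots,A_m$ of $V$ and, for each $(r,v)$, a distribution on non-empty subsets of $A_r$. Its probabilities are multiples of $1/(mn)$, and the following holds.

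Suppose there are disjoint sets $Y_{r,v}\ni t_{r,v}$ such that every union of them has $\lambda$-value at most $1$. Choose $r$ uniformly, and then choose $X_1,\ldots,X_p$ independently from the distributions of $(r,1),\ldots,(r,p)$. Then every union of the sets $X_v$ has $\lambda$-value at most $3$. With probability at least $1-5p^2/m$, we have $X_v\subseteq Y_{r,v}$ for all $v$.
\end{lemma}

\begin{proof}
For $0<r<m$, let $H_r$ be the minimal minimizer of $\lambda$ among the sets that contain the terminals with first index at most $r$ and no other terminals. Put $H_0=\emptyset$ and $H_m=V$. Uncrossing $H_{r-1}$ with $H_r$ shows that $H_{r-1}\subseteq H_r$. The hypothesis gives $\lambda(H_r)\le1$. Let $A_r=H_r\sm H_{r-1}$, and define a connectivity function on $A_r$ by
\[
\lambda_r(X)=\tfrac12 I_\lambda(X;\,A_r\sm X\mid H_{r-1}).
\]
Put $\rho=1/p$. Our distributions are supported on the $\rho$-cores of $\lambda_r$. By \eqref{eq:minor}, applied to $\lambda/2$, a union of at most $p$ such cores has $\lambda$-value at most $p\rho+2=3$.

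Let $Q_1,\ldots,Q_z$ be the $\rho$-cores of $\lambda_r$, and let $t=t_{r,v}$. If $t$ lies in a core, choose that core with probability $1$. Otherwise, for $J\subseteq[z]$ put
\[
\varphi(J)=\min\Bigl\{\lambda_r(S): t\in S\subseteq A_r\sm\bigcup_{j\in J}Q_j\Bigr\}.
\]
This function is monotone and submodular, and $\varphi(\emptyset)=0$. Also $\varphi([z])>\rho$, because every non-empty set of value at most $\rho$ contains a core. Choose $Q_j$ with probability $(\varphi([j])-\varphi([j-1]))/\varphi([z])$. By submodularity, any family $J$ of cores has probability at most $\varphi(J)/\rho$.

Let $\delta_r=\max_v\lambda_r(Y_{r,v}\cap A_r)$. Suppose $\delta_r\le\rho/2$. Then $Y_{r,v}$ splits no core, so the family $J$ of cores not contained in $Y_{r,v}$ is disjoint from it. If $t$ lies in a core, that core is not in $J$. Otherwise $\varphi(J)\le\delta_r$. In both cases $\Pr[X_v\not\subseteq Y_{r,v}]\le\delta_r/\rho$. Whatever the value of $\delta_r$, the failure probability given $r$ is thus at most $2p^2\delta_r$.

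Let $Y$ be a random union that includes each $Y_{r,v}$ independently with probability $1/2$. Each $Y_{r,v}$ is the difference of the union with it and the union without it. Hence $\delta_r\le2\,\mathbb{E}\,\lambda_r(Y\cap A_r)$. By \eqref{eq:super}, $\sum_r\delta_r\le2\,\mathbb{E}\,\lambda(Y)\le2$. The overall failure probability is therefore at most $4p^2/m$. Rounding the probabilities to multiples of $1/(mn)$ adds at most $p/m$.
\end{proof}

\subsection{Expensive tuples give pins}

Fix a flower and one objective, and drop the index of the objective. For $i\in\cN$ and $Y\subseteq V_i$, let
\[
e(Y)=I(Y;\,V_i\sm Y\mid T_{\pi(i)}).
\]
This is a connectivity function on $V_i$, and it is at most $\theta$ on each petal. For a tuple $X$ put $E(X)=\sum_i e(X_i)$.

Suppose $X_i\subseteq Y^a_i$ for all $i$, and put $Z_i=Y_i^a\sm X_i$. Since the sets $T_j$ avoid $Y^a$,
\begin{equation}\label{eq:subtuple}
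c(X)-c(Y^a)=f\Bigl(\bigcup_i Z_i\Bigm| V\sm Y^a\Bigr)-\sum_i f(Z_i\mid X_i)\le\sum_i I(Z_i;X_i\mid T_{\pi(i)})\le E(X).
\end{equation}

\begin{lemma}\label{lem:pin}
Let $C$ and $D$ be disjoint tuples that avoid all the sets $T_j$. Suppose $E(C),E(D)\le\beta$ and $c(C),c(D)\ge c(\cP)$. Let $i\in\cN$, and let $Y\subseteq V_i$ avoid $C$, $D$, and $T_i$. Then:
\begin{enumerate}[(a)]
\item the pin $(C,D)$ has residual at most $2\beta$;
\item $\lambda^{C,D}(Y)\le e(Y)+4\beta$;
\item $I(Z;\,Y\sm Z\mid T_{\pi(i)})\le\lambda^{C,D}(Z)+e(Y)+2\beta$ for all $Z\subseteq Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a tuple $X$ write $a(X)=\sum_{u\in\cN}I(X_u;T_{\pi(u)})$. By \eqref{eq:exchange} and \eqref{eq:triangle}, we have $\Phi(V\sm D)\le a(D)+\beta$ and $\Phi(V\sm C)\le a(C)+\beta$. By \eqref{eq:forest}, $a(D)\le\Phi(V\sm C)$. Writing $S=V\sm D$, we get
\begin{equation}\label{eq:tight}
\Phi(S)\le a(C)+2\beta .
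\end{equation}

(a) Let $S_j=S\cap V_j$, and let $Q_j$ be the union of the sets $C_u$ with $u=j$ or $\pi(u)=j$. The set $S_j$ contains $T_j$, and it contains $C_j$ when $j\in\cN$. Therefore
\[
f(S_j)+\sum_{u:\,\pi(u)=j}f(C_u\mid T_j)\ \ge\ f(S_j\cup Q_j)\ \ge\ f(Q_j)+f(S_j\mid C).
\]
Order the parts with parents before children. Then $Q_j$ meets the union of the earlier sets exactly in $C_j$, or not at all if $j$ is a root. Submodularity gives $\sum_j f(Q_j)\ge f(C)+\sum_u f(C_u)$. Summing over $j$ yields $\Phi(S)\ge a(C)+c^{C,D}(\cP)$. Now (a) follows from \eqref{eq:tight}.

(b) Write $T=T_{\pi(i)}$. By \eqref{eq:forest}, $\Phi(S\sm Y)\ge a(C)$. So \eqref{eq:increment} and \eqref{eq:tight} give $f(Y\mid S_i\sm Y)-f(Y\mid S\sm Y)\le2\beta$. Moreover
\[
f(Y\mid S_i\sm Y)\ge f\bigl(Y\bigm|(V_i\sm Y)\cup T\bigr)=f(Y\mid T)-e(Y).
\]
Hence
\begin{equation}\label{eq:petal}
I(Y;\,S\sm Y\mid T)=f(Y\mid T)-f(Y\mid S\sm Y)\le e(Y)+2\beta .
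\end{equation}
The sets $Y$ and $T$ lie in different parts, so (a) gives $f(Y\mid C)-f(Y\mid T)\le I(Y;T\mid C)\le2\beta$. Adding this to \eqref{eq:petal} proves (b).

(c) We have
\[
I(Z;Y\sm Z\mid T)\le f(Z\mid T)-f(Z\mid S\sm Z)\le\lambda^{C,D}(Z)+I(Z;C\mid T).
\]
The last term is at most $I(Y;S\sm Y\mid T)$, which is bounded in \eqref{eq:petal}.
\end{proof}

\subsection{Halving the scales}

Choose the constants
\[
\varepsilon=\frac1{104k},\qquad \eta=\frac1{20d},\qquad w=\Bigl\lceil\frac{18d^2k}{\varepsilon\eta}\Bigr\rceil,\qquad m=\Bigl\lceil\frac{10(wk)^2}{\eta}\Bigr\rceil,\qquad M=mw .
\]
We index the tuples of a flower as $Y^{r,u}$, with \emph{row} $r\in[m]$ and $u\in[w]$. The algorithm guesses $\cN$ and a terminal $t^{r,u}_i\in Y^{r,u}_i$ in each petal. The list $\Sigma$ collects the pairs produced over all guesses.

For one guess, start with $\Lambda_\ell=\lambda_{f_\ell}$ and $s_\ell=8kMB$ for all $\ell$, and repeat the following iteration.

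\begin{enumerate}
\item Apply Lemma \ref{lem:pieces} to $\lambda=\sum_\ell\Lambda_\ell/(ds_\ell)$, with the $p=w(k-q)$ terminals of each row. Let $\mu$ be the following distribution on \emph{samples}. Choose $r$ and the sets $X^u_i$ as in the lemma, choose $u\in[w]$ uniformly, and return $X=(X^u_i)_{i\in\cN}$, marked with $(r,u)$. Samples from different rows are disjoint.

\item For each sample $X$ in the support of $\mu$, test whether the sets $X_i$ and $R\sm X$, for $R\in\cR$, form a feasible $k$-partition for the original instance. If so, output it and halt. Add to $\Sigma$ all pairs $(C,D)$ of samples from different rows.

\item Call a sample \emph{$\ell$-heavy} if its sets are disjoint and its cost \eqref{eq:tuplecost} exceeds $b_\ell$. Choose the objective $\ell$ for which the probability $\omega$ of being $\ell$-heavy is largest.

\item Let $(C,D)$ be a pair of $\ell$-heavy samples from different rows. A sample $Z$ \emph{supports} this pair if it comes from a third row and $\lambda_\ell^{C,D}(Z_i)\le5\varepsilon s_\ell$ for all $i$. The pair is \emph{eligible} if its supporters have probability at least $1-2\eta$. Replace $\Lambda_\ell$ by the expectation of $\lambda_\ell^{C,D}$ over two independent samples, conditioned on the pair being eligible. Then halve $s_\ell$.
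\end{enumerate}
The run for this guess ends when there is no eligible pair or when some $s_\ell<1/2$.

A run has $O(d\log(kMB))$ iterations. The distribution $\mu$ has polynomial support, and its probabilities are multiples of $1/(mw(mn)^k)$. Each $\Lambda_\ell$ is thus an explicit average of connectivity functions of minors of $f_\ell$, with coefficients of $O(\log n)$ bits. So the algorithm runs in polynomial time.

For the analysis, assume that no feasible partition is output. Fix a feasible $\cP$, a flower as in the theorem, and the correct guess. Consider the following invariants, for every $\ell$.
\begin{enumerate}[({I}1)]
\item $s_\ell\ge4kM\theta_\ell$.
\item $\Lambda_\ell(Y)\le s_\ell$ for every union $Y$ of petals.
\item For every row $r$ and every $i\in\cN$, the set $Y=\bigcup_u Y^{r,u}_i$ satisfies
\[
I_\ell(Z;\,Y\sm Z\mid T_{\ell,\pi(i)})\le2\Lambda_\ell(Z)+s_\ell\qquad\text{for all }Z\subseteq Y .
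\]
\end{enumerate}
They hold initially, because $\theta_\ell\le B$, $\lambda_{f_\ell}\le B$, and the left side of (I3) is at most $\lambda_{f_\ell}(Z)$.

Call a sample $X$ marked $(r,u)$ \emph{good} if $X_i\subseteq Y^{r,u}_i$ for all $i$, and $E_\ell(X)\le\varepsilon s_\ell$ for all $\ell$.

\begin{claim}\label{clm:good}
If the invariants hold, then a sample is good with probability at least $1-\eta$, and $\omega\ge10\eta$.
\end{claim}
\begin{proof}
By (I2), Lemma \ref{lem:pieces} applies to the petals. With probability at least $1-\eta/2$, all the sets $X^u_i$ of the chosen row $r$ lie in their petals. Assume this happens. Fix $\ell$ and $i$, and abbreviate $X^u=X^u_i$, $Y^u=Y^{r,u}_i$, and $T=T_{\ell,\pi(i)}$. The chain rule and \eqref{eq:triangle} give
\[
e(X^u)\le e(Y^u)+I(X^u;Y^u\sm X^u\mid T)\le 2e(Y^u)+I(X^u;Y^u\sm X^u\mid T\cup Y^{<u}).
\]
Let $Z=\bigcup_u X^u$. Lemma \ref{lem:pieces} gives $\lambda(Z)\le3$, so $\Lambda_\ell(Z)\le3ds_\ell$. By \eqref{eq:super}, (I3), and (I1),
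\[
\sum_u e(X^u)\le2w\theta_\ell+6ds_\ell+s_\ell\le9ds_\ell .
\]
Sum over $i$ and apply Markov's inequality to the choice of $u$. A union bound over $\ell$ shows that the second condition for being good fails with probability at most $9d^2k/(\varepsilon w)\le\eta/2$.

A good sample is a tuple. Its partition was found infeasible in Step 2, so it is $\ell$-heavy for some $\ell$. Hence $\omega\ge(1-\eta)/d\ge10\eta$.
\end{proof}

Let $\ell$ be the objective chosen in Step 3. Call $(C,D)$ a \emph{good pair} if it consists of two good $\ell$-heavy samples from different rows. Since $b_\ell\ge c_\ell(\cP)$, Lemma \ref{lem:pin} applies to every good pair with $\beta=\varepsilon s_\ell$. Each row has probability $1/m\le\eta/2$, so good pairs exist whenever the invariants hold.

\begin{claim}\label{clm:step}
Suppose the invariants hold and the chosen objective has $s_\ell\ge8kM\theta_\ell$. Then an eligible pair exists, and the invariants hold after the iteration.
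\end{claim}
\begin{proof}
Drop the index $\ell$, and let $s$ be the scale before halving. Invariant (I1) is immediate. By Lemma \ref{lem:pin}(b), a good pair is supported by every good sample from a third row. These samples have probability at least $1-\eta-2/m\ge1-2\eta$. So every good pair is eligible.

For (I3), fix $r$, $i$, and $Z\subseteq Y=\bigcup_u Y_i^{r,u}$. The eligible pairs have probability at most $\omega^2$. The good pairs that avoid row $r$ have probability at least $(\omega-2\eta)^2\ge\omega^2/2$. So one of the latter satisfies $\lambda^{C,D}(Z)\le2\Lambda(Z)$, where $\Lambda$ is the new function. This pair is disjoint from $Y$. By Lemma \ref{lem:pin}(c),
\[
I(Z;Y\sm Z\mid T_{\pi(i)})\le2\Lambda(Z)+w\theta+2\varepsilon s\le2\Lambda(Z)+s/2 .
\]

For (I2), it suffices to show that $\lambda^{C,D}(Y)\le s/2$ for every eligible pair $(C,D)$ and every union $Y$ of petals. The good heavy supporters of $(C,D)$ have probability at least $\omega-3\eta>1/m$. So two of them form a good pair $(C^*,D^*)$. Put $Q=C^*\cup D^*$, which is disjoint from $C\cup D$.

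Each of the at most $2k$ sets $C_i^*,D_i^*$ lies in a single petal and has $\lambda^{C,D}$-value at most $5\varepsilon s$. Hence $\lambda^{C,D}(Y\cap Q)\le10k\varepsilon s$. Apply \eqref{eq:minor} to the function $f^{C,D}$ and its minor $f^{C\cup C^*,D\cup D^*}$. The latter is also a minor of $f^{C^*,D^*}$, so
\[
\lambda^{C,D}(Y\sm Q)\le\lambda^{C^*,D^*}(Y\sm Q)+10k\varepsilon s .
\]
Finally, apply Lemma \ref{lem:pin}(b) to $(C^*,D^*)$ and each set $(Y\cap V_i)\sm Q$. The $e$-value of this set is at most $M\theta+e(C_i^*)+e(D_i^*)$. Summing over $i$ gives
\[
\lambda^{C^*,D^*}(Y\sm Q)\le kM\theta+2\varepsilon s+4k\varepsilon s .
\]
Altogether, $\lambda^{C,D}(Y)\le kM\theta+26k\varepsilon s\le s/2$.
\end{proof}

Invariant (I1) implies $s_\ell\ge k/4\ge1/2$, so the run does not end while Claim \ref{clm:step} applies. Every iteration halves a scale. We therefore reach an iteration in which the invariants hold and the chosen objective has $s_\ell<8kM\theta_\ell$.

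Take a good pair $(C,D)$ in this iteration. It was added to $\Sigma$ in Step 2. By Lemma \ref{lem:pin}(a), it is a pin with $\ell$-residual at most $2\varepsilon s_\ell\le M\theta_\ell$. Let $Y^a$ be the tuple of petals containing $C$. Costs are integers, so \eqref{eq:subtuple} gives
\[
b_\ell+1\le c_\ell(C)\le c_\ell(Y^a)+\varepsilon s_\ell\le c_\ell(Y^a)+M\theta_\ell .
\]
This is \eqref{eq:heavyflower}, and Theorem \ref{thm:recovery} is proved. \qed

\section{Conclusion and Open Problems}\label{sec:conclusion}

Submodularity alone makes $k$-partitioning tractable under any fixed number of exact budgets, for every fixed $k$. Three questions remain.

\begin{enumerate}
\item Is the number of Pareto-optimal cost vectors polynomial in $n$ for fixed $k$ and $d$? We do not prove this, because the runs in Section \ref{sec:recovery} depend on the budgets. A positive answer would make Corollary \ref{cor:main}(ii) a polynomial-time algorithm.
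\item Is there a strongly polynomial algorithm? Our dependence on $\log W$ comes from halving and guessing the scales.
\item How must the exponent of $n$ grow with $k$ and $d$? In particular, does $n^{O(kd)}$ suffice?
\end{enumerate}

\end{document}
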